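\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cY}{\mathcal Y}
\newcommand{\nto}{\not\to}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\kl}{kl}

\title{Continuity and locality for oriented percolation on transitive digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an infinite unimodular vertex-transitive directed graph of superlinear growth, for example any Cayley digraph of a finitely generated group that is not virtually cyclic. Let $\theta^G(p)$ be the probability that a given vertex starts an infinite open directed path in bond percolation of parameter $p$. We prove that $\theta^G(p)$ is jointly continuous in $p$ and $G$, where $G$ varies in the local topology. We deduce that critical oriented percolation dies out on every such digraph and that its critical point is local. These are the directed forms of the Benjamini--Schramm criticality conjecture and of Schramm's locality conjecture. The argument also gives one short proof of both undirected statements for unimodular transitive graphs.
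\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a directed graph, or \emph{digraph}, and declare each directed edge open with probability $p$, independently of the others. The \emph{forward cluster} $K_o$ of a vertex $o$ is the set of vertices that can be reached from $o$ along open directed paths. We write
\[
\theta^G(p):=\P^G_p(|K_o|=\infty),\qquad p_c(G):=\inf\{p:\theta^G(p)>0\}.
\]
The phase transition at $p_c$ has been studied in two largely separate settings.

In the first, $G$ is a lattice whose edges all point forward in time, and $K_o$ is the history of an infection. Bezuidenhout and Grimmett \cite{BG90} proved that the critical contact process on $\mathbb Z^d$ dies out, and their method gives $\theta(p_c)=0$ for oriented lattices \cite{BG94,GH02}. Swart \cite{Swa09} treated contact processes on nonamenable groups. For general groups the question is recorded as open in \cite{CS26}.

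In the second, $G$ is an undirected transitive graph. This too is a case of the directed model, because replacing each edge by two opposite edges does not change the law of $K_o$. Benjamini and Schramm \cite{BS96} conjectured that $\theta(p_c)=0$ whenever $p_c<1$, and Schramm conjectured that $p_c$ is determined by the local geometry of $G$. Locality was proved by Easo and Hutchcroft \cite{EH23}, and was extended to finite graphs by Easo \cite{Eas24} and to site percolation by Tran and Nguyen \cite{TN26}. The criticality conjecture was settled in 2026, first on $\mathbb Z^d$ \cite{KN24,Led26} and then on all quasi-transitive graphs \cite{OAI26}.

A general transitive digraph has neither a time coordinate nor reversible connections. We ask whether the two main theorems survive without them.
\begin{enumerate}
\item Is the forward cluster finite almost surely at $p_c$?
\item If two transitive digraphs agree on a large ball, are their critical points close?
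\end{enumerate}
Digraphs of linear growth must be excluded. The oriented cylinders $\mathbb Z\times\mathbb Z_n$ have $p_c=1$ and $\theta(p_c)=1$, and they converge locally to the oriented square lattice, which has $p_c<1$. We show that in the unimodular case nothing else goes wrong.

\subsection{Orientation}
The undirected proofs rest on the fact that clusters partition the vertex set, so that one can ask whether two large clusters are the same. Forward clusters overlap without coinciding. They may also drift, so that a vertex with an infinite cluster need not connect to any prescribed distant region.

The main tool in the recent undirected work is also lost. The Kozma--Nitzan inequality \cite{KN24,Led26,Jor26} states that $\P(o\to b)\ge \P(o\to A)\min_{a\in A}\P(a\to b)$ in undirected graphs. It is false for digraphs, an observation for which we claim no novelty. Take $A=\{a_1,a_2\}$, and let the edges $(o,a_i)$, $(a_i,o)$ and $(a_i,b)$ be open with probabilities $0.9$, $1$ and $0.5$. The left side is $0.6975$ and the right side is $0.71775$.

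\subsection{Statement of the main result}
Let $\cD$ be the set of infinite, locally finite digraphs $G=(V,E)$ with connected underlying graph that have the following properties.
\begin{itemize}
\item $G$ is \emph{transitive}: $\operatorname{Aut}(G)$ acts transitively on $V$.
\item $G$ is \emph{unimodular}: $\sum_y F(o,y)=\sum_y F(y,o)$ for every automorphism-invariant $F:V^2\to[0,\infty]$. This identity is the \emph{mass-transport principle}.
\item $G$ has \emph{superlinear growth}: $\sup_n|B_n|/n=\infty$.
\end{itemize}
Here $B_n(x)$ is the ball of radius $n$ in the underlying undirected graph, and $B_n:=B_n(o)$. Opposite edges are allowed and are independent. Every Cayley digraph and every amenable transitive digraph is unimodular. We give $\cD$ the \emph{local topology}, in which $G_i\to G$ if for every $n$ the rooted digraphs induced on $B_n$ are eventually isomorphic.

\begin{thm}\label{thm:main}
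The function $(G,p)\mapsto\theta^G(p)$ is continuous on $\cD\times[0,1]$. Moreover:
\begin{enumerate}
\item Every $G\in\cD$ satisfies $p_c(G)<1$ and $\theta^G(p_c(G))=0$.
\item If $G_i\to G$ in $\cD$, then $p_c(G_i)\to p_c(G)$.
\item If $\theta^{G_0}(p_0)>0$, then there is $c>0$ such that for all $(G,p)$ in a neighbourhood of $(G_0,p_0)$ and all finite sets of vertices $U$,
\[
\P^G_p(U\nto\infty)\le\exp\left(-c|U|^{1/3}\right).
\]
\end{enumerate}
\end{thm}

We write $S\to A$ if an open directed path, possibly of length zero, leads from $S$ to $A$, and $K_S$ for the forward cluster of $S$. By mass transport, the in-degree and out-degree of $G\in\cD$ have a common value $\Delta$. A finite set therefore has as many outgoing as incoming edges. In particular, every nonempty finite set has an outgoing edge, and $\theta^G(1)=1$.

\subsection{Previous work and strategy of the proof}
As in \cite{BG90,GM90,KN24,WY26}, we show that percolation is certified by conditions on a finite ball. Besides classical inequalities, we use one external result, the growth bound of Tessera and Tointon \cite{TT24}. There are three steps.

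\subsubsection{Entropy $\to$ gluing}
Condition on a decreasing event, such as the event that a cluster stays inside a given set. We show that the cluster can also be kept away from all vertices that retain a fair chance of escaping, and that the price is a constant multiple of the entropy that the conditioning spends on the relevant edges. This replaces the Kozma--Nitzan inequality. The proof uses an inequality of van den Berg--Kahn type \cite{BK01,BHK06}. Like the proof of the separation inequality of Wu and Yang \cite{WY26}, it reveals one edge at a time at the boundary of a growing cluster.

\subsubsection{Large clusters $\to$ seeds}
A \emph{seed} is a large forward ball. The use of seeds goes back to \cite{BG90,GM90}. We show, without sprinkling, that if a vertex is unlikely to escape, then so are typical seeds in its future.

\subsubsection{Robust seeds $\to$ expensive traps}
Suppose that a seed escapes from every set of size at most $N$ with high probability. We show that trapping $v$ vertices in such a set has probability at most $\exp(-cv^{1/3})$. To do so we take the most efficient trap. Extremality forces its boundary to be sharp, and then an intersection of its translates is a more efficient trap. Intersecting extremal sets is a familiar device in the connectivity theory of transitive graphs \cite{Wat70}. It is here that we need \cite{TT24}, in the form used by Hartarsky, Severo and Teixeira \cite{HST26}.

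Finally, gluing turns the bound on traps back into a bound on seeds, which closes an induction on $N$.

\subsection{Further discussion}
We do not treat nonunimodular digraphs, whose undirected counterparts are covered by \cite{EH23,OAI26}. Nor do we prove the directed analogue of Easo's theorem on finite graphs \cite{Eas24}, which would concern giant strongly connected components. The exponent $1/3$ in item (3) is chosen for convenience. For undirected graphs and $p>p_c$, the optimal bound is due to Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST26}.

\section{Entropy $\to$ gluing}

In this section $\P$ is the law of finitely many independent bits, not necessarily identically distributed. For a measure $\Q\ll\P$ and a set of bits $J$, let $\Ent_J(\Q)$ be the relative entropy of the $J$-marginal of $\Q$ with respect to that of $\P$. It is increasing in $J$, and we omit $J$ when it consists of all bits. If $\Q=\P(\cdot\mid\cE)$, then $\Ent(\Q)=-\log\P(\cE)$. If $\Q(\mathcal A)=1$ and $\mathcal A$ depends only on $J$, then $\Ent_J(\Q)\ge-\log\P(\mathcal A)$.

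Suppose that some of the bits are the states of the edges $F$ of a finite digraph. Let $K$ be the forward cluster of a set $S$ in this digraph. Let $\cE$ be a decreasing event of positive probability, let $\Q:=\P(\cdot\mid\cE)$, and attach an increasing event $\cY_z$ to each vertex $z$. These events may depend on all the bits.

\begin{prop}\label{prop:glue}
Suppose that on $\cE$, no $z\in K$ satisfies $\cY_z$. Let $A_y:=\{z:\Q(\cY_z)\ge y\}$. Then
\[
\int_0^1 3y^2\log\frac1{\P(K\cap A_y=\emptyset)}\,dy\le54\Ent_F(\Q).
\]
In particular, for every $y\in(0,1]$,
\begin{equation}\label{eq:glue}
\P(K\cap A_y=\emptyset)\ge\P(\cE)^{54/y^3}.
\end{equation}
\end{prop}

For example, taking $\cE=\{o\nto b\}$, $\cY_z=\{z\to b\}$ and $y=1/2$ gives
\[
\P(o\nto b)\le2\max_{a\in A}\P(a\nto b)+\P(o\nto A)^{1/432}.
\]

We need two lemmas of a standard kind, which are proved in the appendix.

\begin{lem}\label{lem:lattice}
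For independent percolation on a finite digraph and all sets of vertices $S,S',A,A'$,
\[
\P(S\nto A)\,\P(S'\nto A')\le\P(S\cup S'\nto A\cap A')\,\P(S\cap S'\nto A\cup A').
\]
Consequently $A\mapsto-\log\P(S\nto A)$ is submodular, and $\P(x\to A\mid S\nto A)$ is increasing in $A$ and decreasing in $S$.
\end{lem}

Write $\kl(a,p)$ for the relative entropy of $\mathrm{Bernoulli}(a)$ with respect to $\mathrm{Bernoulli}(p)$. Suppose that bits $e_1,e_2,\ldots$ are revealed in an adaptive order, generating a filtration $(\cF_i)$. Put
\[
\delta_i:=\kl\big(\Q(e_i=1\mid\cF_{i-1}),\,\P(e_i=1\mid\cF_{i-1})\big).
\]
By the chain rule, $\E_\Q\sum_i\delta_i=\Ent_J(\Q)$ if the bits revealed are exactly those of $J$.

\begin{lem}\label{lem:ent}
The following hold for every $\Q\ll\P$.
\begin{enumerate}
\item If every bit of $J$ is eventually revealed, then $\Ent_J(\Q)\le\E_\Q\sum_{i:e_i\in J}\delta_i$.
\item (Shearer's inequality.) If $\lambda$ is a measure on sets of bits with $\lambda\{J:e\in J\}\le c$ for every bit $e$, then $\int\Ent_J(\Q)\,d\lambda(J)\le c\Ent(\Q)$.
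\item If $\Q(\mathcal A)=1-u\ge1/2$, then $\Ent_J(\Q(\cdot\mid\mathcal A))\le2\Ent_J(\Q)+4\sqrt u$.
\end{enumerate}
\end{lem}

We also use Edmonds' greedy vectors \cite{Edm70}. Let $h$ be a finite, increasing, submodular function on the subsets of $\{z_1,\ldots,z_n\}$, with $h(\emptyset)=0$. Its \emph{greedy vector} for this ordering is
\[
m(z_j):=h(\{z_1,\ldots,z_j\})-h(\{z_1,\ldots,z_{j-1}\})\ge0.
\]
By submodularity, $m(A):=\sum_{z\in A}m(z)\le h(A)$ for every $A$. Equality holds for initial segments.

\subsection{Proof via a potential}
We explore $K$ as follows. Let $R_i$ be the set of vertices reached from $S$ by open edges among $e_1,\ldots,e_i$. An unrevealed edge of $F$ with tail in $R_{i-1}$ is \emph{available} at step $i$. We choose $e_i$ among the available edges by any predictable rule, and we stop when there are none.

Fix $\tau\in(0,\infty)$. For sets of vertices $A$ and $\Omega$, define
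\begin{gather*}
h_i(A):=-\log\E_\P\big[e^{-\tau|K\cap A|}\mid\cF_i\big],\qquad q_i(z):=\Q(\cY_z\mid\cF_i),\\
\Phi_i(\Omega):=\int_0^13y^2\,h_i(\{z\in\Omega:q_i(z)\ge y\})\,dy.
\end{gather*}
Attach to every vertex a pendant out-edge that is open with probability $1-e^{-\tau}$. Then $e^{-h_i(A)}$ is the probability that $R_i$ does not reach the pendant vertices of $A$ through unrevealed edges. So $h_i$ is submodular by Lemma \ref{lem:lattice}. The next lemma does not use the hypothesis of Proposition \ref{prop:glue}.

\begin{lem}\label{lem:step}
If $\Omega$ is $\cF_{i-1}$-measurable, then $\Phi_{i-1}(\Omega)\le\E_\Q[\Phi_i(\Omega)\mid\cF_{i-1}]+54\delta_i$.
\end{lem}

\begin{proof}
Work conditionally on $\cF_{i-1}$, and write $h,q$ for $h_{i-1},q_{i-1}$. Let $p$ and $\tilde p$ be the probabilities that $e_i$ is open under $\P$ and $\Q$. We may assume that $0<p<1$. Since $\cE$ is decreasing, $\tilde p=p(1-w)$ for some $w\in[0,1]$. Write $h^+,q^+$ and $h^-,q^-$ for $h_i,q_i$ when $e_i$ is open and closed respectively, with $q^+:=0$ if $\tilde p=0$.

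The event $\cE\setminus\cY_z$ is decreasing, so Harris' inequality gives $\tilde p(1-q^+(z))\le p(1-q(z))$. Hence
\begin{equation}\label{eq:q}
q^+\ge q-w,\qquad q=\tilde pq^++(1-\tilde p)q^-.
\end{equation}
Order $\Omega$ by decreasing $q$, and let $m^\pm$ be the greedy vectors of $h^\pm$. Opening $e_i$ adds its head to the reached set. So by Lemma \ref{lem:lattice} the set function $h^+-h^-$ is increasing, and therefore $m^+\ge m^-$.

Let $I_y:=\{z\in\Omega:q(z)\ge y\}$, which is an initial segment, and let $\pi_y:=\tilde p(1-w/y)_+^2$. Using $m^\pm\le h^\pm$, and then \eqref{eq:q} and convexity,
\begin{align*}
\E_\Q\Phi_i(\Omega)&\ge\sum_z\big[\tilde p\,m^+(z)q^+(z)^3+(1-\tilde p)\,m^-(z)q^-(z)^3\big]\\
&\ge\sum_zm^-(z)q(z)^3+\tilde p\sum_z\big(m^+(z)-m^-(z)\big)(q(z)-w)_+^3\\
&=\int_0^13y^2\big[(1-\pi_y)h^-(I_y)+\pi_yh^+(I_y)\big]\,dy.
\end{align*}
Since $e^{-h}=pe^{-h^+}+(1-p)e^{-h^-}$, Jensen's inequality gives $h\le(1-\pi)h^-+\pi h^++\kl(\pi,p)$ for every $\pi\in[0,1]$. Thus
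\begin{equation}\label{eq:loss}
\Phi_{i-1}(\Omega)-\E_\Q\Phi_i(\Omega)\le\int_0^13y^2\kl(\pi_y,p)\,dy.
\end{equation}

The right side vanishes if $w=0$, so let $w>0$. We have $\kl(p-x,p)=p\chi(-x/p)+(1-p)\chi(x/(1-p))$, where $\chi(v):=(1+v)\log(1+v)-v$. The ratio
\[
\frac{\chi(v)}{v^2}=\int_0^1\frac{1-s}{1+sv}\,ds
\]
is decreasing, and it lies in $[1/2,1]$ for $v\in[-1,0]$. So $\kl(p-x',p)\le2(x'/x)^2\kl(p-x,p)$ whenever $0<x\le x'\le p$. Apply this with $x=pw$ and $x'=p-\pi_y\le3pw/y$. It gives $\kl(\pi_y,p)\le18\delta_i/y^2$, and the lemma follows from \eqref{eq:loss}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:glue}]
Let $\Omega$ be the set of all vertices. When the exploration stops, $K$ is determined and $q_i$ vanishes on $K$, so the potential is zero. Summing Lemma \ref{lem:step} gives $\Phi_0(\Omega)\le54\Ent_F(\Q)$. Now let $\tau\to\infty$ and use monotone convergence. Inequality \eqref{eq:glue} follows because $A_y$ is decreasing in $y$.
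\end{proof}

\section{Large clusters $\to$ seeds}

Let $G\in\cD$. The \emph{seed} $S_r(z)$ is the set of endpoints of directed paths in $G$, open or not, that start at $z$ and have length at most $r$. For a set of vertices $Y$, the notation $\Ent_Y$ refers to the edges with tail in $Y$.

We say that $(G,p)$ has the \emph{$(\vartheta,r,\rho)$-seed property} if there is a probability measure $\nu$ on $B_\rho$ for which the following holds. Let $X$ be a finite set of vertices. Let $\cE\subseteq\{o\nto X^c\}$ be a decreasing event of positive probability that depends on finitely many edges and on finitely many further independent bits. Then $\Q:=\P_p(\cdot\mid\cE)$ satisfies
\begin{equation}\label{eq:seed}
\vartheta\sum_z\nu(z)\,\Q(S_r(z)\to X^c)^3\le55\Ent_{B_\rho}(\Q).
\end{equation}
It will be essential that the constants in \eqref{eq:seed} do not depend on $r$.

\begin{prop}\label{prop:seed}
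Let $G_0\in\cD$, and suppose that $\theta^{G_0}(p_0)>\vartheta>0$. For every $r\ge0$ there exists $\rho$ such that the $(\vartheta,r,\rho)$-seed property holds throughout a neighbourhood of $(G_0,p_0)$.
\end{prop}

\begin{proof}
Call $y$ \emph{accessible} from $x$ if $G_0$ contains a directed path from $x$ to $y$. Write $x\prec y$ if $y$ is accessible from $x$ but $x$ is not accessible from $y$. Choose $r'\ge r$ so that every vertex of $S_r(z)$ from which $z$ is accessible lies on a closed directed walk through $z$ of length at most $r'$. Let $\Lambda(z)\subseteq B_{r'}(z)$ be the union of $S_r(z)$ with all closed directed walks through $z$ of length at most $r'$. Every vertex of $\Lambda(z)$ is accessible from $z$ inside $\Lambda(z)$. Moreover, for each $x\in\Lambda(z)$, either $z$ is accessible from $x$ inside $\Lambda(z)$, or $z\prec x$.

Put $b:=\Delta|B_{r'}|$ and $\tau:=2(p_0/2)^{2b}/|B_{r'}|$. For $\rho>r'$, let $F$ be the set of edges with tail in $B_\rho$, let $K$ be the forward cluster of $o$ in $F$, and let $\Omega_0:=B_{\rho-r'}$. At $(G_0,p_0)$,
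\[
\lim_{\rho\to\infty}\E e^{-\tau|K\cap\Omega_0|}=\E e^{-\tau|K_o|}\le1-\theta^{G_0}(p_0)<e^{-\vartheta}.
\]
So we can fix $\rho$ with $h_0(\Omega_0)>\vartheta$. This remains true when $G$ agrees with $G_0$ on $B_{\rho+1}$ and $p\ge p_0/2$ is close to $p_0$. Fix such a pair $(G,p)$. We identify the two balls and keep the relation $\prec$ and the sets $\Lambda(z)$ of $G_0$.

Let $\nu$ be a greedy vector of $h_0$ on $\Omega_0$, normalised to have mass one. Then $h_0\ge\vartheta\nu$. Given $X$ and $\cE$, take $\cY_z:=\{S_r(z)\to X^c\}$. The left side of \eqref{eq:seed} is then at most $\Phi_0(\Omega_0)$.

Explore $K$, always choosing an available edge whose tail $x$ is $\prec$-minimal among the tails of available edges. Start with $\Omega=\Omega_0$. Just before revealing the edge, delete from $\Omega$ every $z$ with $x\in\Lambda(z)$. By the end every $z\in K$ has been deleted, so the potential is zero. By Lemma \ref{lem:step}, it suffices to show that the deletions lower the potential by at most $\Ent_F(\Q)$ in expectation.

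Suppose that $z$ is deleted after step $i$, because of the tail $x\in\Lambda(z)$. By subadditivity of $h_i$, the loss is at most $h_i(\{z\})q_i(z)^3$, and $h_i(\{z\})\le\tau$. No edge with tail in $\Lambda(z)$ has yet been revealed.

First suppose that $z\prec x$. If $z$ has been reached, or can still be reached, then $z$ is accessible from the tail $x'$ of an available edge. This would give $x'\prec x$, contrary to the choice of $x$. So $h_i(\{z\})=0$, and there is no loss.

Otherwise $z$ is accessible from $x$ inside $\Lambda(z)$. Let $\mathcal O$ be the event that all edges with tail in $\Lambda(z)$ are open. On $\mathcal O$, the vertex $o$ reaches all of $S_r(z)$, so $\cE$ excludes $\cY_z$. By Harris' inequality,
\[
\Q(\mathcal O\mid\cF_i)=\Q(\mathcal O\setminus\cY_z\mid\cF_i)\le\P(\mathcal O)(1-q_i(z)).
\]
Since $\P(\mathcal O)\ge p^b$, Pinsker's inequality gives $\Ent_{\Lambda(z)}(\Q(\cdot\mid\cF_i))\ge2p^{2b}q_i(z)^2$. By the choice of $\tau$, the loss is at most $\Ent_{\Lambda(z)}(\Q(\cdot\mid\cF_i))/|B_{r'}|$.

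After the exploration stops, reveal the rest of $F$ in any order, and apply Lemma \ref{lem:ent}(1) to $\Q(\cdot\mid\cF_i)$. Each vertex belongs to at most $|B_{r'}|$ of the sets $\Lambda(z)$. So the expected total loss is at most $\E_\Q\sum_j\delta_j=\Ent_F(\Q)$.
\end{proof}

\section{Robust seeds $\to$ expensive traps}

Fix $G\in\cD$, $p\in(0,1)$ and $\vartheta\in(0,1)$, and put
\[
t:=(\vartheta/20000)^2,\qquad C_1:=108(4/t)^3,\qquad\psi(u):=\big(1-\sqrt{u/t}\big)_+.
\]
A \emph{trap} is a pair $(\sigma,X)$, where $X$ is a finite set of vertices and $\sigma:X\to[0,\infty]$. Mark each $x\in X$ as a \emph{source} with probability $1-e^{-\sigma(x)}$, independently of everything else. Let $\cE$ be the decreasing event that no source reaches $X^c$, and let $\Q:=\P(\cdot\mid\cE)$. The \emph{cost}, \emph{escape function} and \emph{volume} of the trap are
\[
L:=-\log\P(\cE),\qquad u(x):=\Q(x\to X^c),\qquad\Vol:=\sum_x\psi(u(x))\le|X|.
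\]
From now on, $\Ent_Y$ also includes the marks on $Y$.

The marks can be represented by edges out of an auxiliary vertex, and increasing $\sigma$ amounts to adding a second such vertex. So by Lemma \ref{lem:lattice}, increasing $\sigma$ decreases $u$ pointwise.

\begin{prop}\label{prop:trap}
For all $\Delta\ge1$ and $\vartheta,p_*\in(0,1)$ there exists $L_0=L_0(\Delta,\vartheta,p_*)$, and for every $\rho$ there exists $D=D(\Delta,\vartheta,p_*,\rho)$, such that the following holds. Let $G\in\cD$ have out-degree $\Delta$, let $p\in[p_*,1)$, and suppose that $(G,p)$ has the $(\vartheta,r,\rho)$-seed property. Let $N\ge1$ be an integer. If
\begin{equation}\label{eq:H}
\P(S_r(o)\nto X^c)\le e^{-L_0}\quad\text{whenever }|X|\le N,
\end{equation}
then every trap with $|X|\le N$ satisfies $\Vol\le D\max\{L,1\}^3$.
\end{prop}

We assume these hypotheses for the rest of the section and write $S(z):=S_r(z)$. Let $C_2\ge1$ be the universal constant from Lemma \ref{lem:geom} below. Fix an even integer $k>10^4C_1^3C_2^2$, and define
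\begin{gather*}
\eta:=\frac1{100\Delta k},\qquad M:=\max\Big\{\frac{24kC_1}t,\frac{2C_1}{p_*\eta}\Big\},\qquad t':=\frac{\eta^2t}M,\qquad\kappa:=\frac{\eta\sqrt{t'}}8,\\
L_0:=2+\frac{648}{\kappa^7t^3},\qquad D_0:=\frac{(2\Delta+1)^\rho}{\sqrt t},\qquad D:=\max\Big\{\frac{D_0}\eta,\,2M,\,25kC_1D_0\Big\}.
\end{gather*}

By unimodularity, $\operatorname{Aut}(G)$ has a Haar measure $\mu$ with $\mu\{g:gx=y\}=1$ for all vertices $x,y$. To \emph{transport} an object from $o$ to $a$ is to apply a $\mu$-uniform automorphism taking $o$ to $a$. Transporting a probability measure and averaging gives an invariant stochastic kernel. By mass transport, this kernel is doubly stochastic.

\subsection{Trapped seeds and their exits}
Given a trap, let $W:=\{z:\Q(S(z)\to X^c)\le1/2\}$ be the set of its \emph{trapped seeds}. Note that $S(z)\subseteq X$ for $z\in W$.

\begin{lem}\label{lem:W}
Every trap satisfies $|W|\ge\Vol-D_0L$. If $|X|\le N$ and $\Vol>D_0L$, then $L\ge L_0-1$.
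\end{lem}

\begin{proof}
Let $\nu(a,z)$ be the kernel obtained by transporting the measure in \eqref{eq:seed}. Suppose that $u(a)<t$. Under $\Q(\cdot\mid a\nto X^c)$, every seed $S(z)$ with $z\notin W$ reaches $X^c$ with probability at least $1/2-t\ge1/4$. By \eqref{eq:seed} and Lemma \ref{lem:ent}(3),
\[
\frac\vartheta{64}\,\nu(a,W^c)\le55\Big(2\Ent_{B_\rho(a)}(\Q)+4\sqrt{u(a)}\Big).
\]
Hence $\nu(a,W)\ge\psi(u(a))-t^{-1/2}\Ent_{B_\rho(a)}(\Q)$. Sum this over all such $a$. The left side sums to at most $|W|$, and by Shearer's inequality the entropies sum to at most $|B_\rho|L$. This proves the first claim.

If $\Vol>D_0L$, then $W$ contains some vertex $z$, and $\frac12e^{-L}\le\P(S(z)\nto X^c)\le e^{-L_0}$.
\end{proof}

Next we show that the exit points of a seed can be spread over $n$ vertices while inspecting only $n$ vertices. Let $K^Z$ be the forward cluster of $S(o)$ using only edges with tail in $Z$.

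\begin{lem}\label{lem:exit}
For every integer $1\le n\le N$ there is a random pair $(Z,\nu_Z)$, where $|Z|\le n$ and $\nu_Z$ is a probability measure, such that $\E\nu_Z(z)\le1/n$ for all $z$, and each realisation satisfies
\[
\P(K^Z\cap A=\emptyset)\le e^{-L_0\nu_Z(A)}\quad\text{for all }A\subseteq V.
\]
\end{lem}

\begin{proof}
Let $Z\subseteq B_{r+n}$ with $|Z|\le n$, so that $K^Z\subseteq B_{r+n}$. The function
\[
A\mapsto\min\{L_0,-\log\P(K^Z\cap A=\emptyset)\}
\]
is a truncation of an increasing submodular function, and so it is submodular. By \eqref{eq:H}, its value on $B_{r+n}\setminus Z$ is $L_0$. Let $L_0\nu_Z$ be a greedy vector on this set. Then $\nu_Z$ satisfies the displayed inequality in the lemma.

Given any probability measure $\phi$ on $B_{r+n}$, the set $Z:=\{\phi>1/n\}$ has at most $n$ elements, and $\sum_z\phi(z)\nu_Z(z)\le1/n$ because $\nu_Z$ vanishes on $Z$. The minimax theorem now gives the required law for $Z$.
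\end{proof}

\subsection{An extremal trap has a sharp boundary}
By Lemma \ref{lem:W}, traps with $|X|\le N$ and $L<1$ have volume at most $D_0\le D$. Suppose for contradiction that Proposition \ref{prop:trap} fails. Choose a trap $(\sigma,X)$ that maximises $\Vol/L^3$ subject to $|X|\le N$ and $L\ge1$. The maximum exists, because cost and volume are continuous in $\sigma\in[0,\infty]^X$ and depend on $X$ only through its induced digraph.

Write $L$, $u$, $\Q$, $W$ for the data of this trap, and $v$ for its volume. Then $v>DL^3\ge DL$. So Lemma \ref{lem:W} gives
\[
|W|\ge(1-\eta)v\qquad\text{and}\qquad L\ge L_0-1\ge1/\kappa.
\]
We first show that almost all of the volume comes from vertices that have almost no chance of escaping.

\begin{lem}\label{lem:core}
The set $U:=\{z:u(z)\le t'\}$ satisfies $|U|\ge(1-2\eta)v$.
\end{lem}

\begin{proof}
Let $n:=\lceil v/(\kappa L)\rceil$. Then $n\le N$ and $n\le2v/(\kappa L)$. Transport the pair from Lemma \ref{lem:exit} to each vertex $a$. This gives a random set $Z_a$ and a doubly stochastic kernel $\bar\nu(a,z)\le1/n$. By mass transport, the expected number of $a$ with $x\in Z_a$ is at most $n$, for every $x$.

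For $a\in W$, let $\Q_a:=\Q(\cdot\mid S(a)\nto X^c)$ and $u_a(z):=\Q_a(z\to X^c)$. Then $u_a\le u$ is the escape function of the trap obtained by setting $\sigma=\infty$ on $S(a)$. This trap has cost in $[L,L+1]$. By extremality its volume is at most $v(1+1/L)^3\le v+7v/L$. Therefore
\begin{equation}\label{eq:variation}
\sum_z\bar\nu(a,z)\big[\psi(u_a(z))-\psi(u(z))\big]\le\frac{7v}{nL}\le7\kappa.
\end{equation}

Now apply Proposition \ref{prop:glue} to $\Q_a$, with starting set $S(a)$, the edges with tail in $Z_a$, and $\cY_z:=\{z\to X^c\}$. Together with Lemmas \ref{lem:exit} and \ref{lem:ent}(3), it gives
\[
L_0\sum_z\bar\nu(a,z)u_a(z)^3\le54\,\E\Ent_{Z_a}(\Q_a)\le54\big(2\,\E\Ent_{Z_a}(\Q)+4\big),
\]
where the expectation is over $Z_a$. By Shearer's inequality, the average of $\E\Ent_{Z_a}(\Q)$ over $a\in W$ is at most $nL/|W|\le4/\kappa$. Since $1-\psi(u_a)\le\sqrt{u_a/t}$, Jensen's inequality gives
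\begin{equation}\label{eq:cloud}
\frac1{|W|}\sum_{a\in W}\sum_z\bar\nu(a,z)\big[1-\psi(u_a(z))\big]\le\frac1{\sqrt t}\Big(\frac{648}{\kappa L_0}\Big)^{1/6}\le\kappa.
\end{equation}

Let $\phi(z):=\sum_{a\in W}\bar\nu(a,z)$, so that $\phi\le1$ and $\sum_z\phi(z)=|W|$. By \eqref{eq:variation} and \eqref{eq:cloud},
\[
\sum_z\phi(z)\big[1-\psi(u(z))\big]\le8\kappa|W|.
\]
Outside $U$ we have $1-\psi(u)\ge\sqrt{t'}$. So $|U|\ge\sum_{z\in U}\phi(z)\ge(1-8\kappa/\sqrt{t'})|W|=(1-\eta)|W|$.
\end{proof}

Put $s:=ML/|U|$, and note that $s\le2M/D\le1$. The next lemma confines about $ML$ sources to a set barely larger than $U$. The cost is only $C_1L$, and $C_1$ does not depend on $M$ or $\eta$.

\begin{lem}\label{lem:sharp}
There is a set $Y$ with $U\subseteq Y\subseteq X$ and $|Y|\le(1+14\eta)|U|$ such that the trap $(s\mathbf 1_U,Y)$ has cost at most $C_1L$. Moreover, at most $|U|/k$ edges leave $U$.
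\end{lem}

\begin{proof}
Add independent sources with intensity $s$ on $U$, giving the trap $(\sigma+s\mathbf 1_U,X)$. Let $L'$, $u'$ and $v'$ be its cost, escape function and volume, and let $I:=\{x:x\to X^c\}$. By Jensen's inequality,
\[
L'-L=-\log\E_\Q e^{-s|I\cap U|}\le s|U|t'\le\eta L.
\]
So $v'\le(1+\eta)^3v$ by extremality.

Let $Y:=\{u'<t/4\}$, which contains $U$ because $u'\le u$. We have $\psi(u')\ge1-\eta$ on $U$ and $\psi(u')\ge1/2$ on $Y$. Thus
\[
(1-\eta)|U|+\tfrac12|Y\setminus U|\le v'\le\frac{(1+\eta)^3}{1-2\eta}|U|,
\]
which gives $|Y\setminus U|\le14\eta|U|$.

Represent the added marks by edges out of an auxiliary vertex. Apply \eqref{eq:glue} to the cluster of this vertex, with $\cY_z:=\{z\to X^c\}$ and $y=t/4$. It shows that $(s\mathbf 1_U,Y)$ has cost at most $54(4/t)^3L'\le C_1L$.

Let $j$ be the number of vertices of $U$ that have an edge into $Y^c$. Independently, each is a source with such an edge open with probability at least $p(1-e^{-s})\ge p_*s/2$. So $jp_*s/2\le C_1L$, and hence $j\le\eta|U|$. The number of edges leaving $U$ is at most $\Delta(j+|Y\setminus U|)\le15\Delta\eta|U|\le|U|/k$.
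\end{proof}

\subsection{Intersecting translates}
We use superlinear growth only through the following consequence of \cite[Corollary 7.1]{TT24}. It is recorded in this form in \cite[proof of Lemma 4.1]{HST26}.

\begin{thm}[Tessera--Tointon]\label{thm:TT}
There is a universal constant $c_0>0$ such that in every connected, locally finite, transitive graph with superlinear growth and degree $m$, the ball of radius $n\ge1$ has at least $c_0mn^2$ vertices.
\end{thm}

For a tuple $g=(g_1,\ldots,g_k)$ of automorphisms, write $U_g:=\bigcap_ig_iU$ and $Y_g:=\bigcap_ig_iY$. Let $\mathbf E$ denote expectation when the $g_i$ are independent and $\mu$-uniform on $\{\gamma:o\in\gamma U\}$. This set has measure $|U|$.

\begin{lem}\label{lem:geom}
There is a universal constant $C_2$ such that the following holds for every even $k\ge2$ and every nonempty finite set $U$. If at most $|U|/k$ edges leave $U$, then $\mathbf E|U_g|\le C_2|U|/k^2$.
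\end{lem}

\begin{proof}
Define
\[
d(x,y):=1-\frac{\mu\{\gamma:x,y\in\gamma U\}}{|U|}=\frac1{2|U|}\int|\mathbf 1_{\gamma U}(x)-\mathbf 1_{\gamma U}(y)|\,d\mu(\gamma).
\]
This is an invariant pseudometric, with
\[
\sum_z(1-d(o,z))=|U|\qquad\text{and}\qquad\mathbf E|U_g|=\sum_z(1-d(o,z))^k.
\]
The sum of $d(o,y)$ over the out-neighbours $y$ of $o$ equals the number of edges leaving $U$ divided by $|U|$. So $d\le1/k$ on every edge of $G$.

Let $\beta(\epsilon):=|\{z:d(o,z)\le\epsilon\}|$, so that $\beta(1/2)\le2|U|$. For $\epsilon\in[1/k,1/2]$, join two distinct vertices whenever $d\le\epsilon$. The resulting graph is transitive and has degree $\beta(\epsilon)-1\ge\beta(\epsilon)/2$. It contains the underlying graph of $G$, so it is connected and has superlinear growth. Its ball of radius $\lfloor1/(2\epsilon)\rfloor\ge1/(4\epsilon)$ has at most $\beta(1/2)$ vertices. Theorem \ref{thm:TT} therefore gives $\beta(\epsilon)\le64\epsilon^2|U|/c_0$. Hence
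\[
\mathbf E|U_g|\le\sum_{j=1}^{k/2}e^{-(j-1)}\beta(j/k)+2^{1-k}|U|\le\frac{C_2|U|}{k^2}.\qedhere
\]
\end{proof}

Intersecting $k$ translates thus divides the volume by at least a constant times $k^2$. By contrast, the cost per vertex grows only linearly in $k$. Let $L_g$ be the cost of the trap $(s\mathbf 1_{U_g},Y_g)$.

\begin{lem}\label{lem:cost}
We have $\mathbf E\big[L_g/|U_g|\big]\le2kC_1L/|U|$.
\end{lem}

\begin{proof}
Let $\mathcal A_i(g)$ be the event that no source in $U_g$ reaches $(g_iY)^c$ using only edges with tail in $Y_g$. Put $c_i(g):=-\log\P(\mathcal A_i(g))$. If all $k$ events hold, then no source leaves $Y_g$. So $L_g\le\sum_ic_i(g)$ by Harris' inequality. By symmetry, it suffices to bound $\mathbf E[c_1(g)/|U_g|]$.

Substitute $g_i=g_1\gamma_i$ for $i\ge2$, and write $\gamma=(\mathrm{id},\gamma_2,\ldots,\gamma_k)$. Since $\mu\{g_1:o\in g_1U_\gamma\}=|U_\gamma|$,
\[
\mathbf E\frac{c_1(g)}{|U_g|}=\frac1{|U|^k}\int_{U_\gamma\ne\emptyset}c_1(\gamma)\,d\mu(\gamma_2)\cdots d\mu(\gamma_k).
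\]
Let $\Q^*$ be the conditioned measure of the trap $(s\mathbf 1_U,Y)$, and use its marks to define $\mathcal A_1(\gamma)$. This event holds $\Q^*$-almost surely and depends only on the bits at $Y_\gamma$. So $c_1(\gamma)\le\Ent_{Y_\gamma}(\Q^*)$.

A given vertex lies in $Y_\gamma$ for a set of $\gamma$ of measure at most $|Y|^{k-1}$. By Shearer's inequality and Lemma \ref{lem:sharp}, the integral is at most $|Y|^{k-1}C_1L$. Finally, $(|Y|/|U|)^{k-1}\le(1+14\eta)^k\le2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trap}]
By Lemmas \ref{lem:geom} and \ref{lem:cost} and Markov's inequality, some $g$ with $U_g\ne\emptyset$ satisfies
\[
|U_g|\le\frac{3C_2|U|}{k^2}\qquad\text{and}\qquad\frac{L_g}{|U_g|}\le\frac{6kC_1L}{|U|}.
\]
Let $u_g$ and $v_g$ be the escape function and volume of the trap $(s\mathbf 1_{U_g},Y_g)$, and let $I:=\{x:x\to Y_g^c\}$. The function $a\mapsto-\log\E_\P e^{-a|I\cap U_g|}$ is concave and vanishes at zero. At $a=s$ it has value $L_g$ and derivative $\sum_{x\in U_g}u_g(x)$. So the average of $u_g$ over $U_g$ is at most
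\[
\frac{L_g}{s|U_g|}\le\frac{6kC_1}M\le\frac t4.
\]
By Jensen's inequality, $v_g\ge|U_g|/2$.

Since $|U|\ge v/2>DL/2$, we get $v_g/L_g\ge D/(24kC_1)>D_0$. Also $|Y_g|\le N$, so Lemma \ref{lem:W} gives $L_g\ge1$. The new trap was therefore a competitor in our extremal problem. But
\[
\frac{v_g}{L_g^3}\ge\frac1{2|U_g|^2}\Big(\frac{|U|}{6kC_1L}\Big)^3\ge\frac{k|U|}{3888\,C_1^3C_2^2L^3}>\frac v{L^3},
\]
a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

The function $\theta$ is the infimum over $n$ of the continuous functions $\P^G_p(|K_o|\ge n)$, so it is upper semicontinuous. It remains to prove lower semicontinuity at a point $(G_0,p_0)$ with $\theta_0:=\theta^{G_0}(p_0)>0$. Since $\theta^G(1)=1$, we need only consider nearby pairs $(G,p)$ with $p<1$.

Take $\vartheta:=\theta_0/2$ and $p_*:=p_0/2$, and let $t$, $C_1$ and $L_0$ be as in Section 4. Fix any $L_1\ge(\Delta+1)(L_0+1)$. The event that some vertex of $\bigcup_rS_r(o)$ has an infinite forward cluster is a tail event of positive probability, so it has probability one. We can therefore choose $r$ such that $S:=S_r(o)$ satisfies
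\[
\P^{G_0}_{p_0}(S\nto\infty)<e^{-C_1L_1}.
\]
Take $\rho$ from Proposition \ref{prop:seed} and $D$ from Proposition \ref{prop:trap}, and put $N_1:=|S|+2DL_1^3$. On some neighbourhood $\mathcal N$ of $(G_0,p_0)$, the out-degree is $\Delta$, we have $p\ge p_*$, the $(\vartheta,r,\rho)$-seed property holds, and
\begin{equation}\label{eq:base}
\P^G_p(|K_S|\le N_1)<e^{-C_1L_1}.
\end{equation}
We also require that $G$ agrees with $G_0$ on $B_r$ throughout $\mathcal N$.

\begin{clm}\label{clm}
Let $(G,p)\in\mathcal N$ with $p<1$. Then $\P(S\nto X^c)\le e^{-L_1}$ for every finite $X$. Consequently every trap satisfies $\Vol\le D\max\{L,1\}^3$.
\end{clm}

We first deduce the theorem from the claim.

\smallskip\noindent\emph{Continuity.}
If $p_0=1$, then we may take $r=0$. The claim gives $\theta\ge1-e^{-L_1}$ on $\mathcal N$, and $L_1$ is arbitrarily large. So suppose that $p_0<1$, and shrink $\mathcal N$ so that $p$ is bounded away from one. Fix $\epsilon\in(0,1)$, and choose $\ell$ with
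\[
\P^{G_0}_{p_0}(\ell\le|K_o|<\infty)<\epsilon^{C_1+1}.
\]

Let $(G,p)\in\mathcal N$, and let $X\supseteq B_{\ell+1}$ be finite. Consider the trap in $X$ whose set of sources is exactly $B_{\ell+1}$, and let $u$ be its escape function. Its cost is at most $\Delta|B_{\ell+1}|\log\frac1{1-p}$. By the claim, the set $Y:=\{u<t/4\}$ satisfies $|Y|\le2\Vol\le N_2$, for a constant $N_2$ that does not depend on $X$ or on $(G,p)\in\mathcal N$.

Let $\xi$ be the configuration on the edges with tail in $B_\ell$, and suppose that $\P(K_o\subseteq X\mid\xi)\ge\epsilon$. These edges have both ends in $B_{\ell+1}$, so fixing them does not change $u$. Lemma \ref{lem:lattice}, applied to the product measure $\P(\cdot\mid\xi)$, gives
\[
\P(z\to X^c\mid o\nto X^c,\,\xi)\ge u(z)\ge t/4\qquad\text{for all }z\notin Y.
\]
So $\P(K_o\subseteq Y\mid\xi)\ge\epsilon^{C_1}$ by \eqref{eq:glue}. The event $\{|K_o|<\ell\}$ is determined by $\xi$, and therefore
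\[
\P(K_o\subseteq X)\le\epsilon+\P(|K_o|<\ell)+\epsilon^{-C_1}\P(\ell\le|K_o|\le N_2).
\]
Letting $X\uparrow V$ gives the same upper bound for $1-\theta^G(p)$. The bound is continuous in $(G,p)$ and is less than $1-\theta_0+2\epsilon$ at $(G_0,p_0)$. This proves that $\theta$ is continuous.

\smallskip\noindent\emph{Items (1) and (2).}
Item (1) follows from continuity, since $\theta^G(0)=0$ and $\theta^G(1)=1$. Now let $G_i\to G$. If $p>p_c(G)$, then $\theta^{G_i}(p)>0$ for large $i$. So $\limsup p_c(G_i)\le p_c(G)$. For the other direction we use the mean-field bound
\begin{equation}\label{eq:mf}
\theta^G(p)\ge1-e^{-(p-p_c(G))}\qquad(p\ge p_c(G)),
\end{equation}
whose proof is recalled in the appendix. If $p>\liminf p_c(G_i)$, then \eqref{eq:mf} and continuity give $\theta^G(p)>0$. So $p_c(G)\le\liminf p_c(G_i)$.

\smallskip\noindent\emph{Item (3).}
A trap whose set of sources is exactly $U$ has volume at least $|U|$. If $|U|>D$, then by the claim its cost is at least $(|U|/D)^{1/3}$, and we let $X\uparrow V$. For $|U|\le D$, use that $\theta\ge\theta_0/2$ near $(G_0,p_0)$.

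\begin{proof}[Proof of Claim \ref{clm}]
Suppose for contradiction that $\P(S\nto X^c)>e^{-L_1}$ for some finite $X$, and choose $X$ with $N:=|X|$ minimal. By \eqref{eq:base}, $N>N_1\ge|S|$.

We check that \eqref{eq:H} holds for this $N$. By minimality, we need only consider a set $X'\supseteq S$ of size exactly $N$. If $1-p\ge e^{-L_0-1}$, pick $x\in X'\setminus S$. Closing all edges into $x$ and using Harris' inequality gives
\[
(1-p)^\Delta\,\P(K_S\subseteq X')\le\P(K_S\subseteq X'\setminus\{x\})\le e^{-L_1}.
\]
If $1-p<e^{-L_0-1}$, pick $x\in X'$ with an edge leaving $X'$. On the event $K_S\subseteq X'$, either this edge is closed or $x\notin K_S$. So
\[
\P(K_S\subseteq X')\le(1-p)+e^{-L_1}.
\]
In both cases $\P(K_S\subseteq X')\le e^{-L_0}$, as required.

Now apply Proposition \ref{prop:trap} to the trap in $X$ whose set of sources is $S$. Its cost is less than $L_1$, so the set $Y:=\{u<t/4\}$ satisfies $|Y|\le2\Vol\le2DL_1^3\le N_1$. By \eqref{eq:glue},
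\[
\P(|K_S|\le N_1)\ge\P(K_S\subseteq Y)\ge e^{-C_1L_1},
\]
which contradicts \eqref{eq:base}. This proves the first assertion. In particular \eqref{eq:H} holds for every $N$, and the second assertion follows from Proposition \ref{prop:trap}.
\end{proof}

\section*{Appendix: Details for some claims in Sections 2 and 5}

\begin{proof}[Proof of Lemma \ref{lem:lattice}]
We follow the method of \cite{BK01} and induct on the number of vertices. If $S\cap S'=\emptyset$, the inequality follows from Harris' inequality and monotonicity. Otherwise pick $x\in S\cap S'$. We may assume that $x\notin A\cup A'$, since otherwise the left side is zero.

Let $\lambda$ be the law of the set of vertices other than $x$ that receive an open edge from $x$. This is a product measure. Let $f(\cdot,\cdot)$ denote the probability of non-connection in the digraph with $x$ removed, and put $T:=S\setminus\{x\}$ and $T':=S'\setminus\{x\}$. Then
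\[
\P(S\nto A)=\sum_J\lambda(J)f(T\cup J,A),
\]
and likewise for the other three probabilities. By induction and monotonicity,
\[
f(T\cup J,A)\,f(T'\cup J',A')\le f(T\cup T'\cup J\cup J',A\cap A')\,f\big((T\cap T')\cup(J\cap J'),A\cup A'\big).
\]
Also $\lambda(J)\lambda(J')=\lambda(J\cup J')\lambda(J\cap J')$. The four functions theorem \cite{AD78} completes the induction.

Submodularity is the case $S=S'$. The two monotonicity statements follow by applying the inequality to the pairs $(S,A)$ and $(S\cup\{x\},A')$ with $A\subseteq A'$, and to the pairs $(S\cup\{x\},A)$ and $(S',A)$ with $S\subseteq S'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ent}]
(1) Define a measure $\tilde\Q$ by running the same revealing rule, sampling each bit of $J$ from $\P$ and every other bit from its conditional law under $\Q$ (arbitrarily where this is undefined). The $J$-marginal of $\tilde\Q$ is that of $\P$. By the chain rule, the relative entropy of $\Q$ with respect to $\tilde\Q$ is $\E_\Q\sum_{i:e_i\in J}\delta_i$. Passing to the $J$-marginals can only decrease it.

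(2) Reveal all bits in a fixed order and integrate (1).

(3) The quantity
\[
(1-u)\Ent_J(\Q(\cdot\mid\mathcal A))+u\Ent_J(\Q(\cdot\mid\mathcal A^c))-\Ent_J(\Q)
\]
is the mutual information under $\Q$ between $\mathbf 1_{\mathcal A}$ and the bits of $J$. It is at most the binary entropy of $u$, which is at most $2\sqrt u$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:mf}]
This is the argument of Duminil-Copin and Tassion \cite{DT16}. For a finite set $T\ni o$, let
\[
\varphi_p(T):=p\sum_{(x,y)\in E,\ x\in T,\ y\notin T}\P_p(o\to x\text{ inside }T).
\]
If $T\subseteq B_{m-1}$, then the BK inequality gives $\P_p(o\to B_{jm}^c)\le\varphi_p(T)^j$. So for $p>p_c$ we have $\varphi_p(T)\ge1$ for every $T$.

Let $X\ni o$ be finite, and let $\mathcal T:=\{x:x\nto X^c\}$. The event $\{\mathcal T=T\}$ is independent of the edges inside $T$. So for $p\in(p_c,1)$, Russo's formula gives
\[
\frac d{dp}\P_p(o\to X^c)=\frac1{p(1-p)}\sum_{T\ni o}\P_p(\mathcal T=T)\varphi_p(T)\ge\P_p(o\nto X^c).
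\]
Integrate from $p_c$ and let $X\uparrow V$.
\end{proof}

\end{document}
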